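# Universality of the stationary horizon for finite-range asymmetric exclusion processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Busani, Seppäläinen and Sorensen proved that the TASEP speed process converges to the stationary horizon, and conjectured the same limit for general exclusion processes. We prove this, in the sense of finite-dimensional distributions, for every fixed irreducible finite-range jump law with nonzero drift. The main step is a non-perturbative proof of convergence to the KPZ fixed point from initial data near equilibrium. For nearest-neighbour ASEP we also prove convergence in the Skorokhod space.

## 1. Introduction

### 1.1 Setting

Let $p:\mathbb Z\setminus\{0\}\to[0,\infty)$ have finite support and nonzero drift. After a reflection and a time change, $\sum_j jp(j)=1$. We assume irreducibility as in [BSS1]: for $x\ne y$, jumps of positive rate lead from $x$ to $y$ or from $y$ to $x$.

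A configuration $\eta\in\{0,1\}^{\mathbb Z}$ is encoded by a height function $h:\mathbb Z\to\mathbb Z$ with $h(x)-h(x-1)=\eta(x)$, interpolated linearly. A jump from $x$ to $y$ lowers $h$ by one on $[x,y)$ if $x<y$, and raises it by one on $[y,x)$ otherwise. All initial conditions use the same Poisson clocks.

Let $\nu_\lambda$ be Bernoulli product measure. Let $W\in[0,1]^{\mathbb Z}$ be the translation-invariant stationary multiclass configuration of [BSS1, Theorem 2.6]. The configurations $\mathbf 1\{W\le\lambda\}$ have laws $\nu_\lambda$ and are jointly stationary. For ASEP, $W$ is the speed process up to an affine map [AAV, ACG].

Fix $\rho\in(0,1)$ and put
$$\chi=\rho(1-\rho),\quad \theta=N^{-1/2},\quad \rho_\mu=\rho+2\chi\mu\theta,\quad t_\tau=\frac{\tau N^{3/2}}{8\chi^2},\quad y_\tau(x)=\frac{xN}{2\chi}+(1-2\rho)t_\tau,$$
$$S_\tau h(x)=2\theta\,\big[h(y_\tau(x))-\rho\, y_\tau(x)+\chi t_\tau\big].$$
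Let $h^\mu$ be the height function of $\mathbf 1\{W\le\rho_\mu\}$ with $h^\mu(0)=0$, and let $H^N_\mu=S_0h^\mu$. This is the process studied in [BSS1], with $v=2\rho-1$.

We write $G$ for the stationary horizon, $\mathcal L$ for the directed landscape, and
$$\mathfrak h\diamond\mathcal L_{\sigma,\tau}(y)=\sup_x\{\mathfrak h(x)+\mathcal L(x,\sigma;y,\tau)\}.$$

### 1.2 Previous results

- For TASEP, $H^N\Rightarrow G$ in $D(\mathbb R,C(\mathbb R))$ [BSS1, Theorem 2.5]. The same limit for general $p$ is Conjecture 2.7 there.
- For nearest-neighbour ASEP, Aggarwal, Corwin and Hegde proved finite-dimensional convergence [ACH1, Corollary 2.14], using a criterion from [BSS3]. Convergence in $D(\mathbb R,C(\mathbb R))$ is listed as open in [BSS3] and [DH].
- Quastel and Sarkar [QS] compared general exclusion processes with TASEP to obtain the KPZ fixed point. In the form now quoted and used [DZ, Section 1 and Theorem 7.6], their theorem covers non-nearest-neighbour laws only in a limiting regime of perturbations of TASEP. Dauvergne and Zhang [DZ] obtained the directed landscape in that regime.

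### 1.3 New results

**Theorem A.** For every $p$ as above and all $\mu_1<\dots<\mu_k$,
$$(H^N_{\mu_1},\dots,H^N_{\mu_k})\Rightarrow(G_{\mu_1},\dots,G_{\mu_k})\quad\text{in }C(\mathbb R)^k .$$
Jointly with this, and jointly over $i$ and rational $\tau>0$, we have $S_\tau h^{\mu_i}_{t_\tau}\Rightarrow G_{\mu_i}\diamond\mathcal L_{0,\tau}$, with one landscape $\mathcal L$ independent of $G$.

**Theorem B.** Fix $p$, $\mu$ and $\tau>0$. Suppose that the increments of $h_0=h_0^N$ have densities bounded in $L^2(\nu_{\rho_\mu})$, and that $S_0h_0\Rightarrow\mathfrak h$ in $C(\mathbb R)$. Then
$$(S_0h_0,\,S_\tau h_{t_\tau})\Rightarrow(\mathfrak h,\,\mathfrak h\diamond\mathcal L_{0,\tau}),$$
with $\mathcal L$ independent of $\mathfrak h$.

**Theorem C.** For nearest-neighbour ASEP, $H^N\Rightarrow G$ in $D(\mathbb R,C(\mathbb R))$.

Theorem C contains the main theorem of [BSS1]. It also extends their convoy limit [BSS1, Theorem 3.1] to ASEP, since that result is deduced from path-space convergence by continuous mapping. We do not prove Skorokhod tightness beyond nearest-neighbour jumps, and we do not treat infinite range. Those parts of the conjecture remain open.

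**Method.** As in [QS], the generator is written as the TASEP generator plus a term $V$ bounded by the Dirichlet form. This term is not small. We multiply it by a complex parameter $z$ and show that every Taylor coefficient at $z=0$ of the resulting error tends to zero. Analytic continuation then reaches $z=1$. The coefficients vanish because gradients of forward and of backward TASEP solutions live on asymptotically disjoint sets of configurations (Proposition 4.3).

### 1.4 Results we quote

**(R1)** For TASEP, suppose $S_0h_0\to\mathfrak h$ locally uniformly and $|S_0h_0(x)|\le C(1+|x|)$. Then $S_\tau h_{t_\tau}\Rightarrow\mathfrak h\diamond\mathcal L_{0,\tau}$. See [MQR], and [ACH1, Theorem 2.12(3)], [ACH2] for general $\rho$.

**(R2)** [DZ, Section 1.1] Let $\mathrm{NW}$ be the set of functions that take rational values on a nonempty finite subset of $\mathbb Q$ and equal $-\infty$ elsewhere. Let $K_{\sigma,\tau}$, for rational $\sigma\le\tau$, be random operators on $\mathrm{NW}$, with $K_{\sigma,\sigma}f=f$. Suppose that:

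- $K_{\sigma,\tau}f$ has the law of $f\diamond\mathcal L_{\sigma,\tau}$;
- operators for disjoint time intervals are independent;
- $g\le K_{\sigma,r}f$ implies $K_{r,\tau}g\le K_{\sigma,\tau}f$, for $\sigma\le r<\tau$;
- $K_{\sigma,\tau}(f+c)=K_{\sigma,\tau}f+c$ for $c\in\mathbb Q$.

Then there is a directed landscape with $K_{\sigma,\tau}f=f\diamond\mathcal L_{\sigma,\tau}$ almost surely.

**(R3)** [BSS2, Theorem 2.1] If $\mathfrak h_i$ are continuous and $\mathfrak h_i(x)/x\to2\mu_i$ as $|x|\to\infty$, then the functions $\mathfrak h_i\diamond\mathcal L_{0,\tau}$, recentred to vanish at $0$, converge jointly in law to $(G_{\mu_i})_i$ as $\tau\to\infty$.

**(R4)** [DOV, Corollary 10.7] For fixed $y,\tau$, we have $|\mathcal L(x,0;y,\tau)+(x-y)^2/\tau|\le\mathbf C\log^2(2+|x|)$ for all $x$, where $P(\mathbf C>a)\le Ce^{-ca^{3/2}}$.

**(R5)** [BS, Theorem 1.1] A second class particle started at $0$ in TASEP under $\nu_\lambda$ satisfies $E(Q_t-(1-2\lambda)t)^2\le C(1+t)^{4/3}$, locally uniformly in $\lambda\in(0,1)$.

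**(R6)** [DW, Theorem 1] A centred planar walk with bounded steps and identity covariance, started inside a convex cone of angle $\alpha$, stays in it for $j$ steps with probability $O(j^{-\pi/(2\alpha)})$.

Section 7 also uses a queueing construction of Martin, stated there.

## 2. The comparison theorem

In Sections 2–5, fix $\mu$ and $\tau$, and put $\bar\rho=\rho_\mu$ and $t=t_\tau$. We work on a ring of even size $n$ with $m=\lfloor\bar\rho n\rfloor$ particles, where $n=n(N)$ is as large as needed. Constants $C,c$ do not depend on $N$, $n$ or $s\in[0,t]$.

Let $\Omega$ be the countable set of height functions with $h(x+n)=h(x)+m$. In all $\ell^2$ spaces below, each point has weight $\theta/\binom nm$.

Let $\sigma_{x,y}$ swap the occupations of nearby sites $x,y$, changing heights only between them. Put $L_{x\to y}=\eta(x)(1-\eta(y))(\sigma_{x,y}-1)$. Then
$$L_{y\to x}^*=L_{x\to y}+\eta(x)-\eta(y).\tag{2.1}$$
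Let $L_0=\sum_xL_{x\to x+1}$ and $L_1=\sum_{x,j}p(j)L_{x\to x+j}$. Put $V=L_1-L_0$ and $L_z=L_0+zV$. These are bounded operators for fixed $n$, and $L_0^*$ generates TASEP with left jumps.

We say that $h$ has a *valley* at $x$ if $\eta(x)\eta(x+1)$ is the word $01$, and a *peak* if it is $10$. An *edge* is a pair $(h,x)$ with a valley at $x\in\mathbb Z_n$. We draw these two sites as a *marker* $\square$. A *form* is a function on edges, and
$$\nabla u(\square)=u(10)-u(01).$$
In such formulas, the heights outside the displayed word are unchanged.

Two edges $(h,x)$ and $(h',x')$ are *$R$-close* if $|x-x'|\le R$ and $h=h'$ outside $[x-R,x+R]$ (mod $n$). A *local operator* on forms is $\mathsf M\omega(e)=\sum_{e'}\mathsf M(e,e')\omega(e')$, summed over $R$-close edges. Here $R$ is fixed, and the coefficients depend only on $x'-x$ and the two local words.

**Lemma 2.1.** We have $V=\nabla^*\mathsf M\nabla$ for a local operator $\mathsf M$. For $z$ in a fixed connected complex neighbourhood of $[0,1]$, we have $\operatorname{Re}\langle u,-L_zu\rangle\ge c\|\nabla u\|^2$. For such $z$, and bounded $g$ with $\nabla g\in\ell^2$, the difference $w_s=e^{sL_z}g-e^{sL_0}g$ satisfies
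$$\|w_t\|^2+\int_0^t\|\nabla w_s\|^2ds\le C\int_0^t\|\nabla e^{sL_0}g\|^2ds.\tag{2.2}$$

*Proof.* The first claim is a form of the sector condition [Va, QS]. Since $\sum jp(j)=1$, we can write $V=\sum_xV_x$ with
$$V_x=\sum_{j>0}\Big[p(j)L_{x\to x+j}+p(-j)L_{x+j\to x}-(p(j)-p(-j))\sum_{i=0}^{j-1}L_{x+i\to x+i+1}\Big].$$
By (2.1), $V_x1=V_x^*1=0$. Let $R$ be the range of $p$, and let $\mathbf 1_x$ restrict forms to markers in $[x,x+R)$. On each orbit of the permutations of $[x,x+R]$, the kernel of $\nabla^*\mathbf 1_x\nabla$ consists of the constants. If $B_x$ is its pseudo-inverse, we may therefore take $\mathsf M=\sum_x\mathbf 1_x\nabla B_xV_xB_x\nabla^*\mathbf 1_x$.

Next, $\operatorname{Re}\langle u,-L_0u\rangle=\frac12\|\nabla u\|^2$, and
$$\operatorname{Re}\langle u,-L_1u\rangle=\tfrac14\sum_{x,j}p(j)\|(\sigma_{x,x+j}-1)u\|^2\ge c\|\nabla u\|^2.$$
The inequality holds because a nearest-neighbour transposition is a bounded product of allowed ones. Convexity gives coercivity on $[0,1]$, and $\|\mathsf M\|\le C$ extends it to a neighbourhood. Pairing $\partial_sw=L_zw+zVe^{sL_0}g$ with $w$ gives (2.2). ∎

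We test the height function against a random barrier $k_0\in\Omega$. Its increments are independent Bernoulli variables, with density $\bar\rho+\theta$ on $(0,n/2]$ and $\bar\rho-\theta$ on $(-n/2,0]$, conditioned to sum to $m$. Independently, $P(k_0(0)=j)\propto e^{-\theta|j|}$.

**Theorem 2.2.** Let $E_N$ be any events determined by $k_0$, and let $g(h)=P(h\le k_0,\ E_N)$. Then $\|e^{tL_1}g-e^{tL_0}g\|\to0$.

Let $k_s$ evolve from $k_0$ under $L_0^*$. A right jump attempt at $x$ replaces $h(x)$ by $\max(h(x-1),h(x+1)-1)$. A left jump attempt replaces $k(x)$ by $\min(k(x-1)+1,k(x+1))$. After either operation, $h\le k$ holds exactly when it held off $x$ before. Reversing the order of the clock rings gives
$$u_s(h):=e^{sL_0}g(h)=P(h\le k_s,\ E_N).$$

For $h$ with valleys at the marked points, define
$$\Pi_s(h,x)=P(h\le k_s,\text{ with equality at }x),$$
$$\Gamma_s(h,X,Y)=P(h\le k_s,\text{ with equality at }X\text{ and }Y).$$
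The function $U_s(h)=P(h\not\le k_s)$ solves $\partial_sU=L_0U$, and
$$\Pi=\nabla U,\qquad\Gamma=-\nabla\nabla U,\qquad|\nabla u|\le\Pi,\qquad|\nabla\nabla u|\le\Gamma.\tag{2.3}$$

## 3. The size of the gradients

Write $\|\cdot\|_{(r)}$ for the norm over two-marker configurations with $Y=X+r$. Let $\Pi_s^{d,\ell}(h,x)$ be the part of $\Pi_s(h,x)$ on which $k_s$ has fewer than $d$ holes in $(x,x+\ell]$ or fewer than $d$ particles in $(x-\ell,x]$.

The law $\pi_s$ of $k_s$ satisfies
$$|\log\pi_s(k)-\log\pi_s(k')|\le C\theta\|k-k'\|_\infty.\tag{3.1}$$
Indeed, $\log\pi_0(k)=-\theta|k(0)|+\beta\,(k(n/2)-k(0))+\text{const}$ with $\beta=O(\theta)$. Moreover $\pi_s=e^{sL_0}\pi_0$, and TASEP updates contract the sup norm.

**Lemma 3.1.** If $e,e'$ are $R$-close and $\ell\ge d=3R+1$, then $\Pi_s(e)\le C_\ell\Pi_s(e')+\Pi^{d,\ell}_s(e)$.

*Proof.* Let $e=(h,x)$ and $e'=(h',x')$, and let $k$ contribute to $\Pi_s(e)-\Pi_s^{d,\ell}(e)$. The wedge $\Lambda(y)=h'(x')+(y-x')^+$ lies above $h'$ everywhere, and above $k$ at $x\pm\ell$. On $[x-\ell,x+\ell]$, replace $k$ by $\min(\max(k,h'),\Lambda)$. The result lies in $\Omega$ and contributes to $\Pi_s(e')$. This map is at most $4^\ell$-to-one and moves $k$ by at most $2\ell$. Apply (3.1). ∎

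**Proposition 3.2.** For $s\le t$ and $2\le r\le n/2$,
$$\|\Pi_s\|\le CN^{-3/4},\qquad\|\Gamma_s\|_{(r)}\le CN^{-3/4}r^{-5/4}.$$
For $N\ge2\ell$, $\|\Pi_s^{d,\ell}\|\le\varepsilon_d(\ell)N^{-3/4}$, where $\varepsilon_d(\ell)\to0$ as $\ell\to\infty$.

*Proof.* Let the increments $\eta$ of $h$ be uniform with $m$ particles. Let $k,k'$ be independent copies of $k_s$, with increments $\kappa,\kappa'$. Let $\mathcal A$ be the set of points maximizing both $h-k$ and $h-k'$.

By (3.1), given $\kappa'$, each vertical position of $k'$ has probability at most $C\theta$. Expanding the squares and summing over the common height at $x$ gives
$$\|\Pi_s\|^2\le C\theta^2\sum_xP(x\in\mathcal A),\qquad\|\Gamma_s\|_{(r)}^2\le C\theta^2\sum_xP(x,x+r\in\mathcal A).\tag{3.2}$$
The same holds for $\Pi_s^{d,\ell}$, with its extra event included.

*Step 1: localization.* Put $\Theta_x=\exp(-\theta[\max(h-k)-(h-k)(x)])$. Define $\Theta'_x$ in the same way from $k'$, and let $w_x=E[\Theta_x\Theta'_x]$. With $x_s=-(1-2\rho)s$, we claim that for $|x|\le n/2$,
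$$w_x\le C_Ne^{-c_N|x|},\qquad w_x\le C(1+|x-x_s|/N)^{-4}.\tag{3.3}$$

By the local central limit theorem, on each half of the ring the laws of $\eta$ and of the increments of $k_0$ have bounded densities with respect to the corresponding product measures. They converge locally to those measures as $n\to\infty$. Also $k_s\ge k_0$, and $k_s(0)-k_0(0)$ is at most a Poisson$(t)$ variable independent of $k_0$. Bounding $\max(h-k)$ below by $(h-k)(0)$ and using Hoeffding's lemma gives the first estimate.

For fixed $N$, the first estimate implies the second outside a bounded set of $x$. For the remaining $x$, say $x=x_s+2jN$ with $j$ large, put $y=\lfloor x_s+jN\rfloor$. Then
$$\Theta_x\le1\wedge\exp\Big(-\theta\sum_{y<i\le x}(\kappa(i)-\eta(i))\Big).$$
The right side is a bounded local function, so we may let $n\to\infty$ and estimate it on $\mathbb Z$.

Couple $\kappa$ with a stationary process $\kappa^+\ge\kappa$ of density $\bar\rho+\theta$, equal to it initially on the positive sites. In TASEP, the discrepancies stay weakly to the left of a second class particle $Q_s$ of $\kappa^+$ started at $0$. By (R5), $P(Q_s>y)\le Cj^{-2}$. On the complement we may replace $\kappa$ by $\kappa^+$, and then the exponential has mean at most $e^{-cj}$. Since $k,k'$ are independent, $w_x\le Cj^{-4}+Ce^{-cj}$. The case $x<x_s$ is symmetric.

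By (3.3), $\sum_xw_x\le CN$, and
$$\sum_x\min(w_x,w_{x+r})\le CN^4r^{-3}\qquad(3N<r\le n/2).$$
There is also an $r_N$, independent of $n$, such that this last sum is at most $r^{-3}$ for $r\ge r_N$.

*Step 2: comparison with independent bits.* Under $\mathbf Q$, let all coordinates of $\eta,\kappa,\kappa'$ be independent Bernoulli$(\rho)$. For an interval $J$, let $O_J$ be the sum of the oscillations on $J$ of the three partial-sum walks, centred by $\rho$. For a union of intervals, add these quantities.

Let $J$ consist of at most two intervals, each of length at most $5N$. Let $J'$ be disjoint from $J$, with $|J'|\le r_N$. We claim that for an event $B$ determined by $J\cup J'$,
$$E[\Theta_x\Theta_x'\mathbf 1_B]\le Cw_x\,\sup\,\mathbf Q\big[e^{C\theta O_J}\mathbf 1_B\mid\text{values on }J'\big].\tag{3.4}$$

Let $F$ be $\Theta_x\Theta'_x$ times the density of $(\eta,\kappa,\kappa')$ with respect to the uniform measure. Fix the values on $J'$. For two assignments $\zeta,\zeta'$ on $J$, couple the uniform laws on the remaining sites monotonically. The height differences then oscillate by at most $C(O_J(\zeta)+O_J(\zeta'))$. By (3.1), $\log F$ changes by at most $C\theta$ times this amount. Averaging over $\zeta'$ with $O_J(\zeta')\le C\sqrt N$ gives
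$$E_{\rm unif}[F\mid\zeta,J']\le Ce^{C\theta O_J(\zeta)}E_{\rm unif}[F\mid J'].$$
For large $n$, the conditional uniform law on $J$ is within a factor $2$ of Bernoulli$(\bar\rho)$ product measure. The latter has density at most $Ce^{C\theta O_J}$ with respect to $\mathbf Q$. This proves (3.4).

*Step 3: a walk in a cone.* Under $\mathbf Q$, let $Z$ have steps $(\kappa-\eta,\kappa'-\eta)$, or their negatives. Let $B_j$ be the event that $Z$ stays in the closed positive quadrant for $j$ steps. The coordinates have correlation $1/2$, so normalizing the covariance turns the quadrant into a cone of angle $2\pi/3$. By (R6), $\mathbf Q(B_j)\le Cj^{-3/4}$. For fixed $K$ and $j\le3N$, we claim that
$$\mathbf Q[e^{K\theta O_{[0,j]}};B_j]\le Cj^{-3/4},\qquad\sup_y\mathbf Q[e^{K\theta O_{[0,j]}};Z_j=y]\le Cj^{-1}.\tag{3.5}$$

For the first bound, cut $[0,j]$ into dyadic blocks of lengths $2^i$, $i\le I$, where $2^I\asymp j$. If $O_{[0,j]}>A\sqrt j$, some block has oscillation greater than $cA\sqrt j\,2^{-(I-i)/4}$. Requiring survival only up to that block gives, for $A\ge1$,
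$$\mathbf Q(B_j,\ O_{[0,j]}>A\sqrt j)\le C\sum_{i\le I}2^{-3i/4}\exp(-cA^22^{(I-i)/2})\le Cj^{-3/4}e^{-cA^2}.$$
For the second bound, use $e^{K\theta O}\le e^{2K\theta O_1}+e^{2K\theta O_2}$, where $O_1,O_2$ belong to the two halves. In each term apply the local central limit bound to the other half.

We also need the walk started from $(\ell,\ell)$. Given $\eta$, the two coordinates of $Z$ are i.i.d. By Jensen's inequality and the one-dimensional estimate, $\mathbf Q(B_{\ell^2},Z_{\ell^2}\ge(\ell,\ell))\ge c\ell^{-2}$. The Markov property then shows that survival for $j$ steps from $(\ell,\ell)$ has probability at most $C\ell^2j^{-3/4}$.

*Step 4: conclusion.* If $x\in\mathcal A$, then $\Theta_x\Theta_x'=1$, and the walks read left and right from $x$ both survive for $N$ steps. By (3.4) and (3.5),
$$P(x\in\mathcal A)\le Cw_xN^{-3/2}.$$
The extra event in $\Pi^{d,\ell}$ concerns the first $\ell$ steps and has $\mathbf Q$-probability at most $C_de^{-c\ell}$. Together with $B_N$, it has probability at most $C_d\ell^2e^{-c\ell}N^{-3/4}$. Cauchy–Schwarz and (3.5) handle the exponential weight.

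If $x,x+r\in\mathcal A$, the walk between these points is an excursion. For $r\le3N$, require survival on its first third, survival backwards on its last third, and a prescribed displacement on its middle third. This gives
$$P(x,x+r\in\mathcal A)\le Cw_xN^{-3/2}r^{-5/2}.$$
For $3N<r\le r_N$, take $J=(x-N,x+2N]\cup(x+r-N,x+r+N]$, and let $J'$ be the gap. Four survival events and a prescribed displacement on $(x+N,x+2N]$ give the bound $C\min(w_x,w_{x+r})N^{-4}$. For $r>r_N$, use the trivial bound $\min(w_x,w_{x+r})$. Now sum over $x$ using Step 1, and apply (3.2). ∎

## 4. Proof of the comparison theorem

### 4.1 Equations for gradients

Let $L^\to$ and $L^\leftarrow$ generate right and left jumps on bonds that do not touch a marker. Write $a,b$ for the letters next to the marker, and define
$$\mathsf A\omega(a\square b)=L^\to\omega+a\,\omega(\square1b)+(1-b)\,\omega(a0\square)-\omega(a\square b),\tag{4.1}$$
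$$\mathsf A'\omega(a\square b)=L^\leftarrow\omega+(1-a)\,\omega(\square0b)+b\,\omega(a1\square)-\omega(a\square b).$$
Then
$$\nabla L_0=\mathsf A\nabla,\qquad\nabla L_0^*=\mathsf A'\nabla.$$
Indeed, the bonds touching the marker contribute $u(a01b)-u(a10b)$ to $L_0u(a10b)$. They contribute $a[u(011b)-u(101b)]+(1-b)[u(a001)-u(a010)]$ to $L_0u(a01b)$. Subtracting gives the first identity, and exchanging $0$ and $1$ gives the second. These identities express the familiar fact that a hole–particle pair moves like a second class particle [FP].

By (2.1), $(L^\leftarrow)^*=L^\to+b-a$. Hence
$$\mathsf G:=(\mathsf A')^*=\mathsf A+b-a.$$
The operators $\mathsf A,\mathsf A',\mathsf G$ have nonnegative off-diagonal entries, so their semigroups preserve positivity. The semigroups have norm at most $e^{Cs}$, because $\langle\omega,L^\to\omega\rangle\le\frac12\langle(L^\to)^*1,\omega^2\rangle\le\frac12\|\omega\|^2$, and likewise for $L^\leftarrow$.

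For two markers $X<Y$, define a killed process with generator $\mathsf B$ as follows. Fill both markers with peaks, and flip every valley at rate one. A marker adjacent to the flipped valley moves to the new peak. If both markers are adjacent to it, the process is killed. With the markers filled by peaks, put
$$\mathsf W\xi(h,X,Y)=\sum_{X<x<Y,\ x\text{ a valley}}\xi(h,x).$$
Clearly $\|\mathsf W\xi\|_{(r)}\le r\|\xi\|$.

**Lemma 4.1.** On configurations with $r=Y-X\le n/2$,
$$\mathsf B\mathsf W\xi=\mathsf W\mathsf A'\xi,\qquad\partial_s\Gamma=\mathsf B^*\Gamma+\mathbf 1_{r=2}\,\Pi(0\square1).$$
In the last term, the word $0\square1$ replaces $\square\square$.

*Proof.* Flipping the valley in $a01b$ destroys it. It creates a valley on the left if $a=0$ and one on the right if $b=1$. The new valleys lie between the markers exactly when the flipped one did. All other valleys persist, and stay on the same side of each marker. This is the action of $\mathsf A'$. At killing, $1010$ becomes $1100$ and no valley remains. The first identity follows.

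For $r\ge3$, apply the computation of (4.1) at both markers. It shows that $\partial_s\Gamma$ equals $L^\to\Gamma$ plus the last three terms of (4.1) for each marker. This is $\mathsf B^*\Gamma$: the adjoint of $L^\leftarrow$ contributes $b-a$ per marker, and the moves $0\square\to\square0$ and $\square1\to1\square$ have total rate $1-a+b$.

For $r=2$, the same computation of the adjoint, including killing, gives
$$\mathsf B^*\Gamma(a\square\square b)=L^\to\Gamma+a\,\Gamma(\square1\square b)+(1-b)\,\Gamma(a\square0\square)-2\Gamma(a\square\square b).$$
On the other hand, $\partial_s\Gamma(a\square\square b)=\mathsf A\Pi(a\square01b)-\mathsf A\Pi(a\square10b)$. By (4.1), this equals the displayed expression plus $\Pi(a0\square1b)$. ∎

### 4.2 Approximate locality

For $2\le|r|\le n/2$, put $\sigma^{(r)}\omega(h,x)=\omega(\sigma_{x+r,x+r+1}h,x)$. Define
$$d_r(\omega)=\|\sigma^{(r)}\omega-\omega\|,\qquad\|\omega\|_*=\|\omega\|+\max_r|r|^{5/4}d_r(\omega).$$

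**Lemma 4.2.**

1. Local operators are bounded for $\|\cdot\|_*$.
2. $\|e^{s\mathsf A}\omega\|_*\le Ce^{Cs}\|\omega\|_*$.
3. For $\mathsf K=\mathsf G$ or $\mathsf K=\nabla\nabla^*$, there are local operators $\mathsf K_\ell$ with $\|(\mathsf K-\mathsf K_\ell)\omega\|\le C\ell^{-1/4}\|\omega\|_*$. In particular, $\|\mathsf K\omega\|\le C\|\omega\|_*$.

*Proof.* For bounded $|r|$ we use $d_r\le2\|\cdot\|$ throughout.

(1) For $|r|$ large, $d_r(\mathsf M\omega)\le C\max_{|r'-r|\le R}d_{r'}(\omega)$.

(2) Only the marker moves and the bonds within distance one of $x+r$ fail to commute with $\sigma^{(r)}$. Thus $\|[\sigma^{(r)},\mathsf A]\omega\|\le C\max_{|r'-r|\le1}d_{r'}(\omega)$ for $|r|$ large. Apply Duhamel's formula to $(\sigma^{(r)}-1)e^{s\mathsf A}\omega$, and then Gronwall's inequality.

(3) The bond at $x+r$ contributes at most $d_r(\omega)$ to $\|\mathsf G\omega\|$. Also $(\nabla\nabla^*\omega)(\cdot,x)=\sum_y\nabla_x\nabla_y^*\omega(\cdot,y)$, and the two factors commute when $|x-y|\ge2$. So the terms with $x-y=r$ have norm at most $Cd_r(\omega)$. In both cases, truncate at $|r|\le\ell$. ∎

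### 4.3 Forward and backward gradients are singular

A *field* is a sequence, indexed by $N$, of time-dependent forms $(\omega_s)_{0\le s\le t}$. Write $\langle\omega,\xi\rangle_t=\int_0^t\langle\omega_s,\xi_s\rangle ds$, with norm $\|\cdot\|_t$. Closures refer to the seminorm $\limsup_N\|\cdot\|_t$. Since $t\asymp N^{3/2}$, Proposition 3.2 gives $\|\Pi\|_t\le C$.

We use three linear spaces of fields.

- $\mathcal S$ consists of the fields with $\sup_s\|\omega_s\|_*=O(N^{-3/4})$.
- $\mathcal D$ is the closure of the set of fields satisfying $|\omega|\le C\Pi$ for some $C$.
- $\mathcal I$ consists of the fields with the following property. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $N$ and all absolutely continuous $\xi:[0,t]\to\ell^2$ with $\xi\ge0$,
$$\langle|\omega|,\xi\rangle_t\le\varepsilon\|\xi\|_t+C_\varepsilon\big\|\big((\partial_s+\mathsf A')\xi\big)^-\big\|_t.$$

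The space $\mathcal I$ is closed, and contains every field dominated in absolute value by one of its members. For real $\xi$ of any sign, $(\partial_s+\mathsf A')|\xi|\ge-|(\partial_s+\mathsf A')\xi|$ for almost every $s$. Hence $\omega\in\mathcal I$ implies, for large $N$,
$$|\langle\omega,\xi\rangle_t|\le\varepsilon\|\xi\|_t+C_\varepsilon\|(\partial_s+\mathsf A')\xi\|_t.\tag{4.2}$$

Lemma 3.1 and the last bound of Proposition 3.2 have two immediate consequences.

**(H1)** Local operators preserve $\mathcal D$.

**(H2)** Let $\omega\in\mathcal I$, let $R$ be fixed, and let $P$ be a set of edges. Suppose each $e\in P$ has an $R$-close edge $e'$ with $\omega(e)\ge\Pi(e')$. Then $\mathbf 1_P\Pi\in\mathcal I$.

**Proposition 4.3.** $\mathcal D\subset\mathcal I$.

*Proof.* It suffices to show that $\Pi\in\mathcal I$.

*Step 1: the pattern $1\square0$.* Define $\tilde\Pi(1\square0)=\Pi(0\square1)$, and $\tilde\Pi=0$ on other edges. Let $\xi\ge0$ and $\zeta=(\partial_s+\mathsf A')\xi$. For $\ell\ge4$, put
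$$\beta(r)=(1-r/\ell)^+,\qquad\Xi(s)=\langle\beta\Gamma_s,\mathsf W\xi_s\rangle.$$
Since $\mathsf W\xi(\square\square)=\xi(1\square0)$, Lemma 4.1 gives
$$\Xi'(s)=\beta(2)\langle\tilde\Pi_s,\xi_s\rangle+\langle\beta\Gamma_s,\mathsf W\zeta_s\rangle+\langle\Gamma_s,[\mathsf B,\beta]\mathsf W\xi_s\rangle.$$

Only four types of move change $r$. Each is injective and changes $\beta$ by at most $1/\ell$. By Proposition 3.2, the last term is bounded in absolute value by
$$\frac C\ell\sum_{r\le\ell}N^{-3/4}r^{-5/4}(r+1)\|\xi_s\|\le C\ell^{-1/4}N^{-3/4}\|\xi_s\|.$$
Similarly, the middle term is at least $-C\ell^{3/4}N^{-3/4}\|\zeta_s^-\|$, and $0\le\Xi(s)\le C\ell^{3/4}N^{-3/4}\|\xi_s\|$.

Multiply by $1-s/t$ and integrate. Since $\int_0^t(1-s/t)\Xi'\le t^{-1}\int_0^t\Xi$, we obtain
$$\langle(1-s/t)\tilde\Pi,\xi\rangle_t\le C(\ell^{-1/4}+\ell^{3/4}/t)\|\xi\|_t+C\ell^{3/4}\|\zeta^-\|_t.$$
Thus $(1-s/t)\tilde\Pi\in\mathcal I$. The part of $\tilde\Pi$ with $s>(1-\delta)t$ has norm $O(\sqrt\delta)$, so $\tilde\Pi\in\mathcal I$. By (H2), $\mathbf 1_{1\square0}\Pi\in\mathcal I$.

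*Step 2: if $\omega\in\mathcal I\cap\mathcal S$, then $\mathsf G\omega\in\mathcal I$.* For fixed $\alpha>0$, the operator $e^{\alpha\mathsf A'}$ is bounded, preserves positivity, and commutes with $\partial_s+\mathsf A'$. Hence its adjoint $e^{\alpha\mathsf G}$ preserves $\mathcal I$.

By Lemma 4.2, $\mathsf G\omega$ lies in the closure of $\mathcal S$. Also $\|(e^{\alpha\mathsf G}-1)\omega'\|\le C\alpha\|\omega'\|_*$ for $\alpha\le1$. Therefore
$$\frac{e^{\alpha\mathsf G}\omega-\omega}\alpha=\frac1\alpha\int_0^\alpha e^{\alpha'\mathsf G}\mathsf G\omega\,d\alpha'$$
tends to $\mathsf G\omega$ in our seminorm as $\alpha\to0$.

*Step 3: all patterns.* Let $P_j$ be the set of edges from which the pattern $1\square0$ can be reached by at most $j$ jumps of $L^\to$. Its indicator is local, so $\mathbf 1_{P_j}\Pi\in\mathcal S$ by (2.3) and Proposition 3.2.

Suppose $\mathbf 1_{P_j}\Pi\in\mathcal I$, which Step 1 gives for $j=0$. For $e\in P_{j+1}\setminus P_j$, one jump near the marker leads to some $e'\in P_j$, so $\mathsf G(\mathbf 1_{P_j}\Pi)(e)\ge\Pi(e')$. Step 2 and (H2) give $\mathbf 1_{P_{j+1}}\Pi\in\mathcal I$.

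Outside $P_{2\ell}$, the marker has $\ell$ zeros on its left or $\ell$ ones on its right. A barrier that lies above $h$ and touches it at the marker must follow that run. Thus $\Pi=\Pi^{1,\ell}$ outside $P_{2\ell}$. Let $\ell\to\infty$. ∎

### 4.4 The perturbation series

For $\gamma\ge0$, put
$$(\mathcal R_\gamma y)_s=\int_0^se^{-\gamma\alpha}e^{\alpha L_0}y_{s-\alpha}\,d\alpha,\qquad T_\gamma=\nabla\mathcal R_\gamma\nabla^*.$$
The function $w=\mathcal R_\gamma y$ satisfies $\gamma\|w\|_t^2+\frac12\|\nabla w\|_t^2\le\langle w,y\rangle_t$. Consequently $\|T_\gamma\|\le2$, and $\|\nabla\mathcal R_\gamma\|\le\gamma^{-1/2}$ for $\gamma>0$.

**Lemma 4.4.** The closure $\mathcal C$ of $\mathcal D\cap\mathcal S$ is preserved by local operators and by $T_0$.

*Proof.* The first claim follows from (H1) and Lemma 4.2. For the second, it suffices to take $\omega\in\mathcal D\cap\mathcal S$.

Fix $\gamma>0$. We have
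$$(T_\gamma\omega)_s=\int_0^se^{-\gamma\alpha}e^{\alpha\mathsf A}\nabla\nabla^*\omega_{s-\alpha}\,d\alpha,$$
and $\nabla\nabla^*\omega\in\mathcal C$ by Lemma 4.2(3). Restrict this integral operator to $\alpha\le A$. It is then bounded, and it preserves $\mathcal S$ by Lemma 4.2(2). It also preserves $\mathcal D$, because $e^{\alpha\mathsf A}$ preserves positivity and $e^{\alpha\mathsf A}\Pi_{s-\alpha}=\Pi_s$.

The remaining integral equals $e^{-\gamma A}\nabla\mathcal R_\gamma y$, where $y_s=\mathbf 1_{s\ge A}e^{AL_0}\nabla^*\omega_{s-A}$. Since $\|\nabla^*\omega\|_t^2=\langle\omega,\nabla\nabla^*\omega\rangle_t\le C$, its norm is at most $C\gamma^{-1/2}e^{-\gamma A}$. Letting $A\to\infty$ gives $T_\gamma\omega\in\mathcal C$.

Now let $\|\zeta\|_t\le1$ and $\xi=(T_0-T_\gamma)^*\zeta$. The function $v^\gamma=\mathcal R_\gamma^*\nabla^*\zeta$ solves $(\partial_s+L_0^*-\gamma)v^\gamma=-\nabla^*\zeta$, and $\xi=\nabla(v^0-v^\gamma)$. Hence $(\partial_s+\mathsf A')\xi=-\gamma T_\gamma^*\zeta$. Proposition 4.3 and (4.2) give
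$$\limsup_N\|(T_0-T_\gamma)\omega\|_t\le4\varepsilon+2\gamma C_\varepsilon.$$
Let $\gamma\to0$ and then $\varepsilon\to0$. ∎

*Proof of Theorem 2.2.* Take real $f=f_N$ with $\|f\|\le1$, and put
$$\Phi_N(z)=\langle f,e^{tL_z}g-e^{tL_0}g\rangle.$$
By (2.3) and Proposition 3.2, $\nabla u\in\mathcal D\cap\mathcal S$. By (2.2), the analytic functions $\Phi_N$ are uniformly bounded on a connected neighbourhood of $[0,1]$.

We have $\Phi_N(0)=0$. By Duhamel's formula, the coefficient of $z^j$, for $j\ge1$, is
$$\big\langle\nabla v,\ \mathsf M(T_0\mathsf M)^{j-1}\nabla u\big\rangle_t,\qquad v_s=e^{(t-s)L_0^*}f.$$
The second factor lies in $\mathcal C\subset\mathcal I$. The first satisfies $\|\nabla v\|_t\le1$ and $(\partial_s+\mathsf A')\nabla v=0$. By (4.2), the coefficient tends to zero.

Every locally uniform subsequential limit of $\Phi_N$ therefore vanishes identically. By Montel's theorem, $\Phi_N(1)\to0$. Since $f_N$ was arbitrary, the theorem follows. ∎

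## 5. Proof of Theorem B

Translate space and height so that $y_\tau(0)$ and the corresponding centring height become zero, up to rounding. Write
$$\bar h(x)=2\theta\big[h(xN/2\chi)-\bar\rho\,xN/2\chi\big].$$
This differs from $S_\tau h(x)$ by $2\mu x+o(1)$.

Fix $\varepsilon>0$, and add to $h_0$ an independent uniform integer in $[0,\varepsilon/\theta]$. This changes rescaled heights by at most $2\varepsilon$.

Now transfer the problem to the ring. Keep the law of $h_0$ on a very large window, and place the remaining particles uniformly on a much larger ring. By finite speed of propagation, the law of $\bar h_t$ on compact sets changes by $o(1)$ in total variation. The increments still have an $L^2$-bounded density. Because of the random shift, the density $f$ of $h_0$ on $\Omega$ satisfies $\|f\|^2\le C/\varepsilon$.

Fix finitely many points $x_i$ and levels $a_i$, and put $\varpi(r)=\min(Br,B+r)$. Under either dynamics, the increments of $h_t$ have an $L^2$-bounded density with respect to the uniform measure. By the half-ring comparison in Section 3 and random walk estimates, we can choose $B$ so that, for large $N$, with probability at least $1-\varepsilon$,
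$$\bar h_t(x)-\bar h_t(x_i)\le\varepsilon+\varpi(|x-x_i|)$$
for all $i$ and all $x$ in the period centred at $0$.

Let $E_N$ be the event that $\bar k_0(x_i)\le a_i+\varepsilon$ for all $i$, and that
$$\bar k_0(x)\ge\min_i\{a_i+\varpi(|x-x_i|)\}$$
throughout that period. The limit of $\bar k_0$ is a Brownian motion, plus $|x|/\chi$, plus an independent Laplace variable. Since $1/\chi>1$, we have $\liminf P(E_N)>0$.

Let $P^1$ and $P^0$ refer to the dynamics $L_1$ and $L_0$. Theorem 2.2 gives
$$P^1(h_t\le k_0,E_N)=P^0(h_t\le k_0,E_N)+o(1).$$
Dividing by $P(E_N)$, we obtain
$$P^1(\bar h_t(x_i)\le a_i-\varepsilon\ \forall i)\le P^0(\bar h_t(x_i)\le a_i+\varepsilon\ \forall i)+\varepsilon+o(1).$$
The same holds with the two dynamics exchanged.

The $L^2$ bound makes $\sup_x|S_0h_0(x)|/(1+|x|)$ tight, so (R1) identifies the TASEP limit. Letting $\varepsilon\to0$ gives convergence of the finite-dimensional distributions of $S_\tau h_t$. The $L^2$ bound at time $t$ gives tightness in $C(\mathbb R)$. For joint convergence, condition on $S_0h_0$ lying in a continuity set of positive probability; this preserves the hypotheses. ∎

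## 6. Proof of Theorem A

We now work on $\mathbb Z$.

### 6.1 Two coupling lemmas

The first lemma is a quantitative form of the macroscopic stability of [BM]. A similar statement is used in [DZ].

**Lemma 6.1.** Let $j\in\{3,4\}$. Uniformly in $h,h'$ and $s\le N^2$, with probability $1-o(1)$,
$$\max_{|x|\le N^j}(h_s-h'_s)\le\max_{|x|\le N^{j+1}}(h-h')+N^{1/4}.$$

*Proof.* By finite speed of propagation, we may suppress all jumps not contained in $(-N^{j+1},N^{j+1}]$. Call a site positive or negative according to the sign of $\eta-\eta'$. The maximum of $h-h'$ is attained at the frozen left endpoint or at a positive site. Label the positive sites, and let the *level* of a label be the value of $h-h'$ at its site.

A clock ring either leaves the discrepancies alone, moves one, or annihilates two of opposite sign. Its *span* is the interval between its two sites. After a move, reassign the labels in the span in their previous order. After an annihilation, delete a uniformly chosen label within distance $R_1$ of the span, and reassign the other labels there in order. Here $R_1$ is a large constant.

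Call a ring *critical* for a label if it is an annihilation within distance $R_1$, or a move whose span contains the label and a negative site. Only critical rings change the level, each by at most $C$. At a critical annihilation, the label is deleted with probability at least $c$.

After a critical move, the label is within a bounded distance of a negative site. By irreducibility, a bounded directed path joins the two sites, in one order or the other. Take a self-avoiding subpath with opposite discrepancies at its ends and none inside. A bounded sequence of rings along it sorts its interior into the form $0\cdots01\cdots1$, moves the two discrepancies together, and annihilates them. If $R_1$ is large, this annihilation is critical. With probability at least $c$, these are the next rings within distance $3R_1$.

Thus, from each critical ring, the label is deleted within $C$ further critical rings with conditional probability at least $c$. The number of critical rings for a label has an exponential tail. A union bound over the labels finishes the proof. ∎

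Consider an evolution from time $t_\sigma$ to time $t_\tau$, and fix $x$. Call a site *pivotal* if flipping its initial occupation, with the initial height at $\lfloor y_\sigma(0)\rfloor$ held fixed, changes the final height at $\lfloor y_\tau(x)\rfloor$. Such a change has size one.

**Lemma 6.2.** Suppose the initial increments have density $F$ with respect to $\nu_{\rho_\mu}$, with $\mu$ in a fixed compact set. For $A\ge A_0$, the expected number of pivotal sites outside $y_\sigma([-A,A])$ is at most $C\|F\|_{L^4}NA^{-1/2}$.

*Proof.* We first extend (R5) to $p$. At fixed density this is in [QV]; we include an argument giving uniformity.

On a ring under $\nu_\lambda$, let $g=\sum_ye^{i\alpha y}(\eta(y)-\lambda)$ with $\alpha\in2\pi\mathbb Z/n$. Let $\tilde g=e^{i\alpha(1-2\lambda)t}g$. For $z\in\{0,1\}$, the identity $\operatorname{Cov}(\eta_t(y),\eta_0(0))=\lambda(1-\lambda)P(Q_t=y)$ gives
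$$2\|g\|^2E^z\big[1-\cos\alpha(Q_t-(1-2\lambda)t)\big]=\|e^{tL_z}g-\tilde g\|^2+\big(\|g\|^2-\|e^{tL_z}g\|^2\big).$$
The last bracket is comparable to $\int_0^t\|\nabla e^{sL_z}g\|^2ds$. Estimate (2.2) holds in $L^2(\nu_\lambda)$ with the same proof. So the right side for $z=1$ is at most $C$ times its value for $z=0$. Let $n\to\infty$ and then $\alpha\to0$. This proves (R5) for $p$.

A site at distance $d\ge AN/2\chi$ from $y_\sigma(0)$ is pivotal only if the second class particle started there deviates from its mean by at least $d/2$. By Chebyshev's and Hölder's inequalities, this has probability at most $C\|F\|_{L^4}(N/d)^{3/2}$. Sum over these sites. ∎

### 6.2 A landscape for each drift

We follow the strategy of [DZ], approximating narrow wedges by random initial data.

Run the clocks for all real times. *Data at time $\sigma\in\mathbb Q$* means a sequence of height functions determined by the clocks before $t_\sigma$ and by independent auxiliary randomness. A *$\mu$-background* is data whose increments have law $\nu_{\rho_\mu}$ and for which $S_\sigma h(0)$ is tight.

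Only countably many sequences are used below, and all are tight, by Theorem B or by compactness of their range. Pass to a subsequence along which they converge jointly in law. For data $h,h'$ at time $\sigma$, write:

- $[h]$ for the limit of $S_\sigma h$;
- $[h]_\tau$ for the limit of its rescaled evolution at time $\tau$;
- $D(h,h')\in[-\infty,\infty]$ for the limit of $2\theta\max_{|x|\le N^4}(h-h')$.

Lemma 6.1 gives
$$[h]_\tau\le[h']_\tau+D(h,h').\tag{6.1}$$

Let $\mathcal P$ be the countable set of continuous piecewise linear functions with finitely many rational breakpoints and rational values there, constant near $\pm\infty$. For a background $h$ and $\varphi\in\mathcal P$, add or delete particles independently so that the density at $y_\sigma(x)$ becomes $\rho_\mu+\chi\theta\varphi'(x)$. After a vertical shift, the resulting data $h^\varphi$ satisfy
$$\sup_{\mathbb R}|S_\sigma h^\varphi-S_\sigma h-\varphi|\to0$$
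in probability. Their densities are bounded in $L^4(\nu_{\rho_\mu})$.

For $f\in\mathrm{NW}$, define
$$K^h_{\sigma,\tau}f=\inf\{[h^\varphi]_\tau:\ \varphi\in\mathcal P,\ [h]+\varphi\ge f\}.$$

*Step 1: comparison and law.* Choose $\varphi_j\in\mathcal P$, measurably in $[h]$, so that $[h]+\varphi_j\downarrow f$ and $\varphi_j\le-j$ outside a fixed compact set. If $D(h,h')<\infty$ and $[h']\ge f$, Dini's theorem gives $\limsup_jD(h^{\varphi_j},h')\le0$. By (6.1),
$$D(h,h')<\infty\ \text{ and }\ [h']\ge f\quad\Longrightarrow\quad[h']_\tau\ge\lim_j[h^{\varphi_j}]_\tau\ge K^h_{\sigma,\tau}f.\tag{6.2}$$
Taking $h'=h^\varphi$ shows that $[h^{\varphi_j}]_\tau\downarrow K^h_{\sigma,\tau}f$.

By the joint convergence in Theorem B, $[h^{\varphi_j}]_\tau$ has the law of $([h]+\varphi_j)\diamond\mathcal L_{\sigma,\tau}$. By (R4) and Dini's theorem, the latter converges locally uniformly to $f\diamond\mathcal L_{\sigma,\tau}$. The sequence $[h^{\varphi_j}]_\tau$ is therefore tight in $C(\mathbb R)$, and its pointwise limit $K^h_{\sigma,\tau}f$ is continuous with that law.

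*Step 2: the choice of $\mu$-background does not matter.* It suffices to compare two independent backgrounds $h,h''$. Let $h'$ equal $h$ on $y_\sigma([-A,A])$ and have the increments of $h''$ elsewhere. For large $A$, build $(h')^\varphi$ with the same modifications as $h^\varphi$.

On the event $[h]+\varphi\ge f$, (6.2) gives $[(h')^\varphi]_\tau\ge K^{h''}_{\sigma,\tau}f$. The Efron–Stein inequality and Lemma 6.2 give
$$E\big|[(h')^\varphi]_\tau(x)-[h^\varphi]_\tau(x)\big|^2\le C_\varphi A^{-1/2}.$$
Let $A\to\infty$ and take the infimum over $\varphi$. Then $K^h\ge K^{h''}$, and equality follows by symmetry. Call the common operator $K^\mu_{\sigma,\tau}$.

*Step 3: the hypotheses of (R2).* We may use a fresh independent background for each time interval. Hence operators on disjoint intervals are independent, and $K^\mu_{\sigma,\tau}$ is independent of any given data at time $\sigma$. Commutation with shifts follows from (6.1).

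Suppose $g\le K^\mu_{\sigma,r}f$ and $[h]+\varphi\ge f$. At time $r$, the evolution of $h$ is a $\mu$-background. By Lemma 6.1 with $j=4$, the evolution of $h^\varphi$ is at finite distance $D$ from it. Also $[h^\varphi]_r\ge g$. By (6.2), $[h^\varphi]_\tau\ge K^\mu_{r,\tau}g$. Taking the infimum gives monotonicity. Thus (R2) produces a landscape $\mathcal L^\mu$.

Finally, let $h'$ satisfy the hypotheses of Theorem B, with $D(h,h')<\infty$ for some $\mu$-background $h$. Applying (6.2) to all $f\le[h']$ gives $[h']_\tau\ge[h']\diamond\mathcal L^\mu_{\sigma,\tau}$. Both sides have the same law, so
$$[h']_\tau=[h']\diamond\mathcal L^\mu_{\sigma,\tau}\quad\text{almost surely.}\tag{6.3}$$

### 6.3 One landscape for all drifts

Fix $i$, $x$ and $\tau$, and abbreviate $\mathcal L^\mu=\mathcal L^\mu_{0,\tau}$. Take i.i.d. uniform variables $(\upsilon_y)$. For a step function $a$, let $h^{(a)}$ vanish at $0$ and have increments $\mathbf 1\{\upsilon_y\le\rho_{a(2\chi y/N)}\}$. Then
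$$[h^{(a)}]=b+2\int_0^{\,\cdot}(a-\mu_i),$$
where $b$ is a Brownian motion with drift $2\mu_i$, independent of the landscapes.

Let $\mu,\mu+\varepsilon\in[\mu_1,\mu_k]$. Put $A'=\log^{2/3}(1/\varepsilon)$ and $A=\varepsilon^{-2}$. For $\lambda\in[\mu,\mu+\varepsilon]$, let $a_\lambda$ equal $\mu_i$ on $[-A',A']$, equal $\mu$ on the rest of $[-A,A]$, and equal $\lambda$ elsewhere. The density of the increments of $h^{(a_\lambda)}$ has $L^4(\nu_{\rho_\lambda})$-norm at most $e^{CA'}$.

As $\lambda$ increases, each outer site flips at rate $2\chi\theta$. Lemma 6.2 therefore gives
$$E\big|[h^{(a_{\mu+\varepsilon})}]_\tau(x)-[h^{(a_\mu)}]_\tau(x)\big|\le C\varepsilon e^{CA'}A^{-1/2}=o(\varepsilon).$$

By (6.3), the two terms are $[h^{(a_\lambda)}]\diamond\mathcal L^\lambda(x)$ for $\lambda=\mu+\varepsilon$ and $\lambda=\mu$. By (R4) and Gaussian tail bounds, the maximizers in these expressions and in $b\diamond\mathcal L^\lambda(x)$ lie in $[-A',A']$, except with probability $Ce^{-cA'^2}=o(\varepsilon)$. On that interval, $[h^{(a_\lambda)}]=b$. Hence, uniformly in $\mu$,
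$$E\big[1\wedge|b\diamond\mathcal L^{\mu+\varepsilon}(x)-b\diamond\mathcal L^\mu(x)|\big]=o(\varepsilon).$$
Summing over finer and finer equal partitions of $[\mu_1,\mu_i]$ gives $b\diamond\mathcal L^{\mu_i}=b\diamond\mathcal L^{\mu_1}$ almost surely.

Now let $b_i=[h^{\mu_i}]$ be the limit of $H^N_{\mu_i}$. It has the law of $b$, and the family $(b_i)$ is independent of the landscapes. By (6.3) and the last identity,
$$[h^{\mu_i}]_\tau=b_i\diamond\mathcal L^{\mu_1}_{0,\tau}\qquad\text{for all }i\text{ and all rational }\tau>0.$$

We conclude as in [BSS3]. By stationarity and translation invariance of $W$, these $k$ functions, recentred at $0$, have the law of $(b_i)$ for every $\tau$. Letting $\tau\to\infty$ in (R3) identifies that law as the law of $(G_{\mu_i})$. Every subsequential limit is thus the one claimed. ∎

## 7. Proof of Theorem C

Let $q=p(-1)/p(1)\in[0,1)$. Fix $a>0$, and put $X(\mu)=H^N_\mu(a)-H^N_\mu(-a)$. This is a nondecreasing step function, and
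$$\sup_{|x|\le a}|H^N_\mu(x)-H^N_{\mu'}(x)|\le|X(\mu)-X(\mu')|.\tag{7.1}$$
Divide a bounded interval $I$ into cells of length $\delta$. Let $\Sigma_\delta$ be the sum of the squared increments of $X$ over the cells. Let $\Sigma_0=\lim_{\delta\to0}\Sigma_\delta$ be the sum of the squared jumps. We show that their means are close.

*Upper bound for $E\Sigma_\delta$.* Let $Y(x)=2B(x)+2\delta x$, with $B$ a standard two-sided Brownian motion. By the definition of $G$ [BSS1, Appendix D], $G_{\mu+\delta}-G_\mu$ has the law of $\sup_{y\le\cdot}Y(y)-\sup_{y\le0}Y(y)$.

Its increment over $[-a,a]$ thus has the law of $(\mathfrak m_\delta-\mathfrak e)^+$. Here $\mathfrak m_\delta=\max_{[0,2a]}Y$, and $\mathfrak e$ is an independent exponential variable of rate $\delta$. The second moment is at most $\delta E\mathfrak m_\delta^3/3$. Each $X(\mu)$ has bounded fourth moments, so Theorem A gives
$$\limsup_NE\Sigma_\delta\le\tfrac13|I|\,E\mathfrak m_\delta^3.\tag{7.2}$$

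*Lower bound for $E\Sigma_0$.* We use Martin's construction of the two-type stationary measure on $\mathbb Z$ [Ma]. Up to reflection, the sites with $\lambda<W\le\lambda+\varepsilon$ are the unused services of a stationary discrete-time queue. Arrivals and services are independent Bernoulli sequences with densities $\lambda$ and $\lambda+\varepsilon$. A service with a simultaneous arrival is used. Any other service is unused with probability $q^j$ when the queue length is $j$.

The queue length is a birth–death chain. Its stationary law is proportional to $\alpha^j/\prod_{i=1}^j(1-q^i)$, where
$$1-\alpha=\frac{\varepsilon}{(\lambda+\varepsilon)(1-\lambda)}.$$
So length $j$ has probability at least $(1-\alpha)\alpha^jc_j$, where $c_j=\prod_{i>j}(1-q^i)\to1$.

Let $M$ be the maximum of the partial sums of services minus arrivals across the lattice window corresponding to $[-a,a]$. It is independent of the initial queue length $j$, and at least $(M-j)^+$ services in the window are unused. Let the cell size tend to zero at fixed $N$. Bounded convergence gives
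$$E\Sigma_0\ge\int_I\frac{8\chi\theta^3}{\rho_\mu(1-\rho_\mu)}\sum_{j\ge0}c_j\,E_\mu\big[((M-j)^+)^2\big]\,d\mu,$$
where under $E_\mu$ both sequences have density $\rho_\mu$. Since $2\theta M\Rightarrow\mathfrak m_0$, Fatou's lemma yields
$$\liminf_NE\Sigma_0\ge\tfrac13|I|\,E\mathfrak m_0^3.\tag{7.3}$$

*Tightness.* By (7.2) and (7.3), $\lim_{\delta\to0}\limsup_NE[\Sigma_\delta-\Sigma_0]=0$. If $\mu'<\mu<\mu''$ lie in one cell, then
$$(X(\mu)-X(\mu'))\,(X(\mu'')-X(\mu))\le\Sigma_\delta-\Sigma_0.$$
Apply this to the partition and to its shift by $\delta/2$. It follows that, for $\mu',\mu''$ in any compact set,
$$\sup_{\substack{\mu'<\mu<\mu''\\ \mu''-\mu'\le\delta/2}}\min\{X(\mu)-X(\mu'),\,X(\mu'')-X(\mu)\}\to0$$
in probability, as $N\to\infty$ and then $\delta\to0$. In addition, $E[X(\mu+\delta)-X(\mu)]=4a\delta$, which controls the endpoints of the parameter interval.

By (7.1), and since $a$ is arbitrary, these are the standard modulus conditions for tightness in $D(\mathbb R,C(\mathbb R))$; see [Bi, Theorem 13.3], whose modulus comparison holds in any metric space. Theorem A supplies tight marginals and identifies the limit. ∎
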